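\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\mtrank}{\operatorname{mt-rank}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\br}{br}

\title{Toral elements and the number of simple modules}
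\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the number of simple modules of every reduced enveloping algebra $\uu(\g,\chi)$ of a finite dimensional restricted Lie algebra. It is the Euler characteristic of the variety of toral elements of $\g$, with coefficients in the Artin--Schreier sheaf of $\chi$. This follows from an extension, to all finite group schemes, of Brauer's count of the simple modules of a finite group. We also compute the rank of the Cartan matrix and prove an analogue of Glauberman's counting theorem. For reductive Lie algebras we obtain a count in terms of Springer fibres in good characteristic; Bezrukavnikov, Mirkovi\'c and Rumynin proved this for primes above the Coxeter number.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. By a theorem of Brauer, a finite group has as many simple modules over $k$ as it has $p$-regular conjugacy classes. Now let $\g$ be a finite dimensional restricted Lie algebra over $k$. Each simple $\g$-module is a module over one of the reduced enveloping algebras
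\[
\uu(\g,\chi)=U(\g)/(x^p-x^{[p]}-\chi(x)^p : x\in\g),\qquad \chi\in\g^*,
\]
and we write $s(\g,\chi)$ for the number of isomorphism classes of simple $\uu(\g,\chi)$-modules. This number has been computed for particular families, such as the Witt algebra \cite{Ch}. For reductive Lie algebras it is known when $\chi$ has standard Levi form (see \cite{Ja}), and for all $\chi$ when $p$ exceeds the Coxeter number, by the solution of a conjecture of Lusztig in \cite{BMR1,BMR2}. We know of no earlier formula, even a conjectural one, that applies to every $\g$.

The answer is expected to involve tori. Benkart and Feldvoss conjecture that $s(\g,\chi)\leq p^{\mtrank(\g)}$, where $\mtrank(\g)$ is the largest dimension of a torus in $\g$ \cite[Conjecture 3.4]{BF}. Briggs and Rubio y Degrassi \cite{BR1} discuss this conjecture for the Lie algebra $\HH^1(A)$ of a finite dimensional algebra, whose maximal tori they identify with duals of fundamental groups. They also suggest that these tori should be studied together, as a moduli space. Our main result is that the topology of such a space determines $s(\g,\chi)$ exactly. Consider the variety of toral elements
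\[
X(\g)=\{x\in\g : x^{[p]}=x\}.
\]
Fix a prime $\ell\neq p$, and let $\LL_\chi$ be the rank one $\ell$-adic local system on $X(\g)$ defined by the Artin--Schreier equation $w^p-w=\chi(x)$. We write $G_0$ for the Grothendieck group of finite dimensional modules, tensored with $\overline{\Q}_\ell$.

\begin{theorema}\label{A}
For every finite dimensional restricted Lie algebra $\g$ and every $\chi\in\g^*$ there is a natural isomorphism
\[
\br\colon G_0(\uu(\g,\chi))\longrightarrow H^*(X(\g),\LL_\chi),
\]
and the cohomology vanishes in odd degrees. In particular, $s(\g,\chi)$ is the Euler characteristic of $(X(\g),\LL_\chi)$. For $\chi=0$ the map $\br$ is an isomorphism of rings.
\end{theorema}

The map $\br$ takes the place of the Brauer character. As $x$ varies, its eigenspaces on a module form vector bundles, and $\br$ records their Chern characters. The count can also be stated without cohomology: over sufficiently large finite fields the sum of $e^{2\pi i\operatorname{Tr}\chi(x)/p}$ over all toral elements is a polynomial in the size of the field, and its value at $1$ is $s(\g,\chi)$ (Corollary \ref{points}).

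Theorem \ref{A} and Brauer's theorem both come from one statement about a finite group scheme $G$. Let $X(G)$ be the scheme of homomorphisms $\mu_N\to G$, where $N>0$ annihilates every diagonalizable subgroup of $G$. If $G$ is a finite group, this is a copy of its set of $p$-regular elements.

\begin{theorema}\label{B}
For every finite group scheme $G$ over $k$, the space $G_0(G)$ is isomorphic to the $G(k)$-invariant part of the Borel--Moore homology of $X(G)$, and this part lies in even degrees. Hence the number of simple $G$-modules is the Euler characteristic with compact supports of $X(G)/G(k)$.
\end{theorema}

The Cartan matrix of a finite group is always nonsingular. For Lie algebras this fails, and the failure is measured by the non-compactness of $X(\g)$.

\begin{theorema}\label{C}
The map $\br$ identifies the span of the projective $\uu(\g,\chi)$-modules with the image of $H^*_c(X(\g),\LL_\chi)\to H^*(X(\g),\LL_\chi)$. Thus the rank of this map is the rank of the Cartan matrix.
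\end{theorema}

Fixed point formulas now become statements about modules. The next one is an analogue of the equality given by the Glauberman correspondence \cite{Gl}.

\begin{theorema}\label{D}
Let $\sigma$ be a restricted automorphism of $\g$ which fixes $\chi$ and has finite order prime to $p$. Then the number of $\sigma$-stable simple $\uu(\g,\chi)$-modules is $s(\g^\sigma,\chi|_{\g^\sigma})$.
\end{theorema}

For reductive groups, Theorem \ref{A} removes the Coxeter number bound from the total count of \cite{BMR1,BMR2}.

\begin{theorema}\label{E}
Let $\g$ be the Lie algebra of a connected reductive group $\bG$. Assume that $p$ is good and does not divide the order of the fundamental group of $[\bG,\bG]$. For a toral element $x$, choose a parabolic subgroup $P_x$ with Levi factor $C_{\bG}(x)$, and let $\mathfrak n_x$ be the Lie algebra of its unipotent radical. Then for every $\chi\in\g^*$,
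\[
s(\g,\chi)=\sum_{x\in X(\g)/\bG}\dim H^*(\PP_{x,\chi}),
\qquad
\PP_{x,\chi}=\{gP_x : \chi(\Ad(g)\mathfrak n_x)=0\}.
\]
\end{theorema}

We do not settle the Benkart--Feldvoss conjecture in general. Theorem \ref{A} turns it into a bound on Betti numbers, and we verify that bound for all $\chi$ for the general linear, symplectic and orthogonal Lie algebras in odd characteristic (Corollary \ref{classical}).

The proofs of Theorems \ref{A}--\ref{D} use no classification of Lie algebras. The main tool is Thomason's localization theorem. The resulting isomorphism in $K$-theory (Proposition \ref{kunneth}) is a form of the decomposition of Vezzosi and Vistoli \cite{VV}, and the map is modelled on To\"en's character for stacks \cite{To}. Such decompositions usually compute the $K$-theory of a stack from its fixed loci. Here the $K$-theory of the stack is elementary, and we use it to find the motive of the fixed locus. The passage from a K\"unneth formula to a Tate motive is in the spirit of Totaro \cite{Tot}.

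\subsection*{Outline}
Section \ref{s1} introduces the varieties and the map $\br$. Section \ref{s2} collects what we need about $K$-theory and motives. Theorems \ref{A} and \ref{B} are proved in Section \ref{s3}, and Theorem \ref{C} in Section \ref{s4}. Section \ref{s5} contains Theorems \ref{D} and \ref{E}, and the application to $\HH^1(A)$.

\section{The variety of toral elements}\label{s1}

Put $E=\overline{\Q}_\ell$. Cohomology has coefficients in $E$ unless a sheaf is indicated, and Tate twists are ignored except when we count points. All schemes are quasi-projective over $k$. We write $K(Z)$ and $K'(Z)$ for the sum of all Quillen $K$-groups of vector bundles and of coherent sheaves on $Z$ respectively, tensored with $E$.

\begin{definition}
Let $G$ be a finite group scheme. Choose $N>0$ annihilating every diagonalizable subgroup scheme of $G$, for example the order of $G$, and a primitive $N$th root of unity $\zeta\in E$. The scheme $X(G)$ of homomorphisms $\mu_N\to G$ is closed in the affine space of linear maps $k[G]\to k[\mu_N]$, and $G$ acts on it by conjugation.

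For a $G$-module $V$, the universal homomorphism splits $V\otimes\mathcal O_{X(G)}$ into weight bundles $V_i$, for $i\in\Z/N$. We set
\[
\Phi(V)=\sum_{i\in\Z/N}\zeta^i[V_i]\in K_0(X(G)).
\]
Since $V\mapsto V_i$ is exact and weights add under tensor products, $\Phi$ is a ring homomorphism $G_0(G)\to K_0(X(G))$.
\end{definition}

A restricted Lie algebra $\g$ is the Lie algebra of a unique group scheme $G$ of height at most one. The $G$-modules are the modules over $\uu(\g)=\uu(\g,0)$. Over a commutative $k$-algebra $B$, homomorphisms $\mu_p\to G$ correspond to toral elements of $\g\otimes B$ \cite[II, \S7]{DG}. In this case we take $N=p$. Then $X(G)=X(\g)$, and the fibre of $V_i$ at $x$ is the $i$-eigenspace of $x$ on $V$. The following is a standard property of schemes of tori; compare \cite{FV}.

\begin{lemma}\label{smooth}
The scheme $X(\g)$ is smooth, and its tangent space at $x$ is $[x,\g]$.
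\end{lemma}

\begin{proof}
Let $J\subseteq B$ be an ideal of square zero, and let $x\in\g\otimes B$ be toral modulo $J$. Then $y=x^{[p]}-x$ lies in $\g\otimes J$, commutes with $x$, and satisfies $y^{[p]}=0$. Hence $(x+y)^{[p]}=x^{[p]}=x+y$, which proves smoothness. If $x\in\g$ is toral, then $x+\varepsilon y$ is toral over the dual numbers exactly when $(\operatorname{ad}x)^{p-1}y=y$. This means that $y\in[x,\g]$.
\end{proof}

We deal with $\chi$ by means of a central extension. Let $\hat\g=\g\oplus kc$, with $c$ central and
\[
(x+\lambda c)^{[p]}=x^{[p]}+(\chi(x)^p+\lambda^p)c .
\]
The element $c$ is toral, and its eigenvalues give a decomposition
\begin{equation}\label{split}
\uu(\hat\g)=\prod_{j\in\F_p}\uu(\g,j\chi).
\end{equation}
Setting $w=-\lambda-\chi(x)$ identifies $X(\hat\g)$ with the covering $w^p-w=\chi(x)$ of $X(\g)$. Its structure group $\F_p$ is generated by $\tau\colon y\mapsto y+c$. We define $\LL_\chi$ to be the summand of the direct image of the constant sheaf on which $\tau^*$ acts by $\zeta$. It is the pullback along $\chi$ of a nontrivial Artin--Schreier sheaf, its dual is $\LL_{-\chi}$, and $H^*(X(\g),\LL_\chi)$ is the $\zeta$-eigenspace of $\tau^*$ on $H^*(X(\hat\g))$.

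If $c$ acts on a $\uu(\hat\g)$-module $V$ by the scalar $j$, then $\tau^*V_i=V_{i-j}$. Therefore
\begin{equation}\label{shift}
\tau^*\Phi(V)=\zeta^j\Phi(V).
\end{equation}

\begin{definition}
Regard a $\uu(\g,\chi)$-module $V$ as a $\uu(\hat\g)$-module on which $c=1$. Its \emph{Brauer character} is $\br(V)=\ch\Phi(V)$. By \eqref{shift} this lies in $H^*(X(\g),\LL_\chi)$. For $\chi=0$ we trivialize $\LL_0$ using the section $\lambda=0$, so that $\br$ is the map $\ch\circ\,\Phi$ for $\g$ itself.
\end{definition}

\section{Equivariant $K$-theory and motives}\label{s2}

Let $H=\mathrm{GL}_n$, with diagonal torus $T$ and Weyl group $\Sigma$. The representation rings of $T$ and $H$, tensored with $E$, are $R=E[t_1^{\pm1},\dots,t_n^{\pm1}]$ and $R^\Sigma$. Recall that $R$ is free of rank $n!$ over $R^\Sigma$. For actions of $H$ or $T$ on a smooth variety, equivariant vector bundles and equivariant coherent sheaves have the same $K$-theory \cite{Th1}. The next result is the usual consequence of homotopy invariance and the projective bundle theorem.

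\begin{proposition}[\cite{Th1,Me}]\label{flag}
If $Y$ is a smooth $H$-variety, then the natural map $R\otimes_{R^\Sigma}K^H(Y)\to K^T(Y)$ is an isomorphism.

If $\mathcal U$ is a vector bundle of rank $n$ on a scheme $Z$, and $Z'\to Z$ is the bundle of decompositions $\mathcal U=L_1\oplus\dots\oplus L_n$ into lines, then $R\otimes_{R^\Sigma}K'(Z)\to K'(Z')$ is an isomorphism. Here $t_j$ acts as $[L_j]$, and the elementary symmetric functions act as the exterior powers of $\mathcal U$.
\end{proposition}

A point $z\in(E^\times)^n$ is a maximal ideal of $R$, and we write $M_z$ for the localization of an $R$-module at $z$. If $M$ is supported at finitely many points, then $M=\bigoplus_zM_z$, and $M_z$ is the generalized eigenspace on which $t_j$ has eigenvalue $z_j$. Let $D_z\subseteq T$ be the intersection of the scheme-theoretic kernels of those monomials in the $t_j$ which take the value $1$ at $z$.

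\begin{proposition}[{\cite[Th\'eor\`eme 2.1 and \S3]{Th2}}]\label{local}
Let $Y$ be a smooth $T$-variety and $i\colon Y^{D_z}\to Y$ the inclusion of the fixed scheme. Then $Y^{D_z}$ is smooth, and $i_*\colon K^T(Y^{D_z})_z\to K^T(Y)_z$ is an isomorphism. Moreover $i^*i_*$ is multiplication by a unit of $K_0^T(Y^{D_z})_z$, so $i^*$ is also an isomorphism at $z$.
\end{proposition}

We also use Voevodsky's category of geometric motives over $k$ with rational coefficients; see \cite{Ke,CD} for the following facts in positive characteristic. The category is generated, as a thick subcategory, by the motives $M(S)(m)$ with $S$ smooth and $m\in\Z$. Every scheme $X$ has a motive with compact support $M^c(X)$, and the groups $\Hom(M(S)(m)[i],M^c(X))$ are, up to reindexing, the rational higher Chow groups of $X\times S$. The $\ell$-adic realization sends $M^c(X)$ to the Borel--Moore homology $H^{\rm BM}_*(X)$, the dual of $H^*_c(X)$.

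\begin{lemma}\label{motive}
Let a finite group $\Gamma$ act on a scheme $X$. Suppose that for every smooth $S$ the external product
\[
K'_0(X)^\Gamma\otimes K(S)\longrightarrow K'(X\times S)^\Gamma
\]
is an isomorphism, and that $K_0'(X)^\Gamma$ is finite dimensional. Then the Riemann--Roch map $K'_0(X)^\Gamma\to H_*^{\rm BM}(X)^\Gamma$ is an isomorphism, and the target lies in even degrees.
\end{lemma}

\begin{proof}
The hypothesis also holds with coefficients in $\Q$, since the external product is defined over $\Q$. The Riemann--Roch theorem identifies rational $K'$-theory with the rational higher Chow groups, compatibly with automorphisms and with these products \cite{Bl}. Thus the product
\[
\CH_*(X)_\Q^\Gamma\otimes\CH_*(S,*)_\Q\longrightarrow\CH_*(X\times S,*)_\Q^\Gamma
\]
is bijective. A homogeneous basis of $\CH_*(X)^\Gamma_\Q$, in dimensions $d_j$ say, defines a morphism
\[
\textstyle\bigoplus_j\Q(d_j)[2d_j]\longrightarrow M^c(X)^\Gamma .
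\]
We have just seen that it becomes an isomorphism after applying $\Hom(M(S)(m)[i],-)$, for all $S$, $m$ and $i$. Its cone is therefore zero. Now take $\ell$-adic realizations.
\end{proof}

\section{Simple modules and toral elements}\label{s3}

Let $G$ be a finite group scheme, and put $X=X(G)$ and $\Gamma=G(k)$. Let $U$ be a nonzero direct sum of copies of the regular representation $k[G]$. Choosing a basis of $U$ embeds $G$ in $H=\mathrm{GL}(U)=\mathrm{GL}_n$. The quotient $Y=G\backslash H$ is a smooth affine $H$-variety, and $F=H/T$ is the variety of decompositions $U=L_1\oplus\dots\oplus L_n$.

Fix a smooth variety $S$ on which all groups act trivially. By descent, the $K$-theories of equivariant coherent sheaves satisfy
\[
K^G(S)=K^H(Y\times S)\quad\text{and}\quad K^G(F\times S)=K^T(Y\times S),
\]
and $t_j$ acts on the latter as $[L_j]$. A $G$-equivariant coherent sheaf on $S$ is a coherent module over $kG\otimes\mathcal O_S$, where $kG=k[G]^*$. D\'evissage along the radical of $kG$ gives $K^G(S)=G_0(G)\otimes K(S)$. So by Proposition \ref{flag},
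\begin{equation}\label{up}
K^G(F\times S)=R\otimes_{R^\Sigma}\big(G_0(G)\otimes K(S)\big).
\end{equation}

Let $a\in(\Z/N)^n$. Each point of $F$ determines a homomorphism $\mu_N\to H$ with weight $a_j$ on $L_j$. Let $i_a\colon F_a\to F$ be the closed subscheme where this homomorphism factors through $G$, and let $\rho_a\colon F_a\to X$ be the resulting $G$-equivariant map. Its image is the open and closed subscheme $X_a$ on which each weight bundle $U_i$ has rank $\#\{j:a_j=i\}$. Over $X_a$, the scheme $F_a$ is the bundle of decompositions of all the $U_i$ into lines. We write $\zeta^a=(\zeta^{a_1},\dots,\zeta^{a_n})$.

\begin{lemma}\label{restrict}
The $R$-modules $K^G(F\times S)$ and $K^G(F_a\times S)$ are supported at the points $\zeta^b$ with $b\in(\Z/N)^n$. The restriction $i_a^*$ is an isomorphism between their components at $\zeta^a$.
\end{lemma}

\begin{proof}
If $D_z$ fixes a point $Gh$ of $Y$, then $hD_zh^{-1}\subseteq G$. So $N$ annihilates $D_z$, which means that $z=\zeta^b$ for some $b$. For $z=\zeta^a$ the group $D=D_z$ is the image of the homomorphism $\mu_N\to T$ with weights $a$. The preimage of $Y^D$ in $H$ is the scheme of all $h$ with $hDh^{-1}\subseteq G$, and this is also the preimage of $F_a$. Hence $K^G(F_a\times S)=K^T(Y^D\times S)$. Both statements now follow from Proposition \ref{local}.
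\end{proof}

Since $D$ acts trivially on $Y^D\times S$, every $T$-equivariant sheaf there splits functorially into weight spaces for $\mu_N\to D$. Let $\theta_a$ be the automorphism of $K^G(F_a\times S)$ which multiplies the part of weight $i$ by $\zeta^i$. Let $\pi^*$ be the functor that forgets the action of $G$, and set
\[
\phi_a=\pi^*\theta_a\colon K^G(F_a\times S)\longrightarrow K'(F_a\times S)^\Gamma .
\]
The bundle $L_j$ has weight $a_j$. For a $G$-module $V$, the weight $i$ part of $V\otimes\mathcal O_{F_a}$ is $\rho_a^*V_i$. Consequently, for $m\in K^G(F_a\times S)$ and $y\in K(S)$,
\begin{equation}\label{linear}
\theta_a(t_jm)=\zeta^{a_j}t_j\theta_a(m)
\quad\text{and}\quad
\phi_a([V]\otimes y)=\rho_a^*\Phi(V)\boxtimes y .
\end{equation}

\begin{lemma}\label{forget}
The map $\phi_a$ is bijective on the component at $\zeta^a$, and zero on all other components.
\end{lemma}

\begin{proof}
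By \eqref{linear}, $\theta_a$ carries the component at $\zeta^b$ to the component at $\zeta^{b-a}$. So we must show that $\pi^*$ is bijective on the component at $1$ and zero on the others. The second claim holds because each $[L_j]$ acts unipotently on $K'(F_a\times S)$.

The functor $\pi^*$ has an exact right adjoint $\pi_*$. It pulls a sheaf back to $G\times F_a\times S$ and pushes it forward along the action. Filtering $k[G]$ by the powers of its radical, and using the additivity theorem, we find that on $K'(F_a\times S)$
\begin{equation}\label{mackey}
\pi^*\pi_*=|G^\circ|\sum_{g\in\Gamma}g_* ,
\end{equation}
where $|G^\circ|$ is the order of the identity component. Hence $\pi^*$ maps onto the $\Gamma$-invariants. On the other hand, $\pi_*\pi^*$ is multiplication by the class of $k[G]$. By the choice of $U$, this class is a nonzero scalar multiple of $t_1+\dots+t_n$, which is invertible at $1$. Hence $\pi^*$ is injective on that component.
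\end{proof}

\begin{proposition}\label{kunneth}
For every smooth $S$, the map
\[
\Phi_S\colon G_0(G)\otimes K(S)\longrightarrow K'(X\times S)^\Gamma,\qquad [V]\otimes y\longmapsto\Phi(V)\boxtimes y,
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Lemmas \ref{restrict} and \ref{forget} give an isomorphism
\begin{equation}\label{iso1}
(\phi_ai_a^*)_a\colon K^G(F\times S)\longrightarrow\bigoplus_aK'(F_a\times S)^\Gamma .
\end{equation}
It is $R$-linear if we now let $t_j$ act on the summand indexed by $a$ as $\zeta^{a_j}[L_j]$. Let $R^\Sigma$ act on $K'(X\times S)$ through restriction to $G$ followed by $\Phi$. The pullbacks $\rho_a^*$ then define a $\Gamma$-equivariant map
\begin{equation}\label{iso2}
R\otimes_{R^\Sigma}K'(X\times S)\longrightarrow\bigoplus_aK'(F_a\times S).
\end{equation}
We claim that this is an isomorphism as well.

The scheme $X$ is the disjoint union of the $X_a$, with one term for each $\Sigma$-orbit of indices. So fix an orbit $\Omega$, and put $M=K'(X_a\times S)$ for $a\in\Omega$. Let $\Sigma_a$ be the stabilizer of $a$. Applying Proposition \ref{flag} to each $U_i$ in turn, and rescaling the variables, gives
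\[
K'(F_a\times S)=R\otimes_{R^{\Sigma_a}}M .
\]
Here the $m$th elementary symmetric function in the variables $t_j$ with $a_j=i$ acts on $M$ as $\zeta^{im}[\Lambda^mU_i]$. This extends the action of $R^\Sigma$. Classes of rank zero act nilpotently, so $M$ is killed by a power of the maximal ideal of $R^{\Sigma_a}$ below $\zeta^a$.

Let $\widehat R_a$ be the completion of $R$ at $\zeta^a$. The completions of $R^{\Sigma}$ and of $R^{\Sigma_a}$ below $\zeta^a$ are both equal to $(\widehat R_a)^{\Sigma_a}$. It follows that
\[
R\otimes_{R^\Sigma}M=\bigoplus_{a\in\Omega}\widehat R_a\otimes_{(\widehat R_a)^{\Sigma_a}}M=\bigoplus_{a\in\Omega}R\otimes_{R^{\Sigma_a}}M,
\]
which proves the claim.

By \eqref{linear}, the identifications \eqref{up} and \eqref{iso2} turn the isomorphism \eqref{iso1} into $R\otimes_{R^\Sigma}\Phi_S$. As $R$ is free over $R^\Sigma$, the map $\Phi_S$ is an isomorphism.
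\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Taking $S$ to be a point in Proposition \ref{kunneth} gives $G_0(G)\cong K_0'(X)^\Gamma$. The proposition for general $S$ then supplies the hypothesis of Lemma \ref{motive}. Finally, $H^{\rm BM}_*(X)^\Gamma$ is dual to $H^*_c(X/\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{B} to the group scheme of $\hat\g$. The group $\Gamma$ is trivial, and $X(\hat\g)$ is smooth by Lemma \ref{smooth}. Under Poincar\'e duality the Riemann--Roch map is the Chern character times the invertible Todd class. Hence
\[
\ch\circ\,\Phi\colon G_0(\uu(\hat\g))\longrightarrow H^*(X(\hat\g))
\]
is an isomorphism, and there is no odd cohomology. By \eqref{shift} it matches the decomposition \eqref{split} with the eigenspace decomposition of $\tau^*$. The summand with $j=1$ is $\br$. For $\chi=0$ it is a ring homomorphism, because $\Phi$ and $\ch$ are.
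\end{proof}

Passing to dual modules shows that $s(\g,\chi)=s(\g,-\chi)$. So by Poincar\'e duality, $H^*_c(X(\g),\LL_\chi)$ also lies in even degrees and has dimension $s(\g,\chi)$.

\section{Projective modules}\label{s4}

The Cartan matrix is encoded by the regular bimodule, so we compute its Brauer character. In this section $X=X(\g)$, and $G$ is the group scheme of $\g$. Note that $X(\g\oplus\g)=X\times X$.

\begin{proposition}\label{diagonal}
The Brauer character of the $\g\oplus\g$-module $\uu(\g)^*$ is $\sum_C\lambda_C[\Delta_C]$. Here $C$ runs over the connected components of $X$, the class $[\Delta_C]$ is that of the diagonal of $C\times C$, and every scalar $\lambda_C$ is nonzero.
\end{proposition}

\begin{proof}
Let $G'=G\times G$, containing $G$ as the diagonal. The module $U=k[G']$ is a sum of regular representations for both groups. We apply the constructions of Section \ref{s3} to both, with $S$ a point, and mark the objects belonging to $G'$ with a prime. The inclusion $j\colon F_a\to F'_a$ is the pullback of the diagonal of $X\times X$ along $\rho_a'$.

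The map $f\colon Y\to Y'$ is finite and flat, and $f_*\mathcal O_Y$ is the bundle attached to the $G'$-module $k[G'/G]=\uu(\g)^*$. Let $f_a$ be the induced map of $D$-fixed schemes. We work in the components at $\zeta^a$. By Proposition \ref{local} we have $1=i_{a*}(v)$ for a unit $v$, and $i'^*_ai'_{a*}$ is multiplication by a unit $v'$. Therefore
\[
i_a'^*f_*(1)=v'f_{a*}(v)=f_{a*}(v''),
\]
where $v''=f_a^*(v')v$ is a unit of $K_0^G(F_a)_{\zeta^a}$.

The functor $f_{a*}$ preserves weights, so $\theta'_af_{a*}=f_{a*}\theta_a$. We also have $f_{a*}\pi_*=\pi'_*j_*$, since both are the direct image along $F_a\to[F'_a/G']$. By \eqref{mackey} and Lemma \ref{forget}, each $m$ in the component at $1$ equals $|G|^{-1}\pi_*\pi^*m$. Hence
\[
\pi'^*f_{a*}m=|G|^{-1}\pi'^*\pi'_*j_*\pi^*m=|G|\,j_*\pi^*m .
\]
Taking $m=\theta_a(v'')$ gives $\rho_a'^*\Phi(\uu(\g)^*)=|G|\,j_*\phi_a(v'')$. The class $\phi_a(v'')$ is a unit of $K_0(F_a)$, so it has nonzero rank on every component.

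Now take Chern characters. Each component of $X\times X$ lies in the image of some $\rho'_a$. Over it, $\rho_a'$ has connected fibres and is injective on cohomology. We conclude that $\br(\uu(\g)^*)$ vanishes on $C\times C'$ for $C\neq C'$. On $C\times C$ it is a nonzero multiple of $[\Delta_C]$, plus terms of degree above $2\dim C$. These terms vanish because $C\times C$ is affine of dimension $2\dim C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
First let $\chi=0$. Consider the class of $\uu(\g)^*$ in $G_0(\uu(\g))\otimes G_0(\uu(\g))$. Contracting the second factor with the functional dual to a simple module amounts to applying a primitive idempotent on that side. This produces the classes of the indecomposable injective modules, which are the indecomposable projectives.

On the other hand, the dual of $H^*(C)$ is $H^*_c(C)$, and contraction with $[\Delta_C]$ is the natural map $H_c^*(C)\to H^*(C)$. So the statement follows from Proposition \ref{diagonal}. For general $\chi$, apply this to $\hat\g$ and take the $\zeta$-eigenspace of $\tau^*$.
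\end{proof}

\begin{corollary}
The Cartan matrix of $\uu(\g)$ is nonsingular if and only if $\g$ is nilpotent.
\end{corollary}

\begin{proof}
A component of $X$ of positive dimension has $H^0_c=0$. So $H^*_c(X)\to H^*(X)$ is onto exactly when $X$ is finite. By Lemma \ref{smooth} this means that all toral elements are central, or equivalently that all semisimple elements are central. Every element has a semisimple iterated $p$th power, so by Engel's theorem this is equivalent to nilpotence.
\end{proof}

\section{Applications}\label{s5}

\subsection{Counting toral elements}

\begin{corollary}\label{points}
Suppose that $\g$, $\chi$ and all simple $\uu(\g,\chi)$-modules are defined over $\F_q\subseteq k$. Then
\[
\sum_{x\in X(\g)(\F_q)}\zeta^{\operatorname{Tr}_{\F_q/\F_p}\chi(x)}=\sum_ib_iq^i,
\]
where the numbers $b_i=\dim H^{2i}_c(X(\g),\LL_\chi)$ add up to $s(\g,\chi)$.
\end{corollary}

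\begin{proof}
By Theorem \ref{A}, the space $H^{2i}(X(\g),\LL_{-\chi})$ is spanned by linear combinations of $i$th Chern characters of bundles defined over $\F_q$. So the geometric Frobenius acts on it by $q^i$. By Poincar\'e duality it also acts on $H^{2i}_c(X(\g),\LL_\chi)$ by $q^i$. Now apply Grothendieck's trace formula. The sign convention for the additive character is irrelevant, since $x\mapsto-x$ preserves $X(\g)$.
\end{proof}

\subsection{Automorphisms and gradings}

\begin{proof}[Proof of Theorem \ref{D}]
Extend $\sigma$ to $\hat\g$ by fixing $c$. It then acts on $X(\hat\g)$, commutes with $\tau$, and has fixed locus $X(\hat\g^\sigma)$. Since $\sigma$ has order prime to $p$ and $\tau$ has order $p$, the fixed point formula of Deligne and Lusztig \cite[Theorem 3.2]{DL} says that the alternating traces satisfy
\[
\operatorname{tr}\big(\sigma\tau^i,H^*_c(X(\hat\g))\big)=\operatorname{tr}\big(\tau^i,H^*_c(X(\hat\g^\sigma))\big)
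\]
for all $i$. By Poincar\'e duality the same holds for $H^*$. Projecting to the $\zeta$-eigenspaces, we find that the trace of $\sigma$ on $H^*(X(\g),\LL_\chi)$ is $s(\g^\sigma,\chi|_{\g^\sigma})$. The map $\br$ commutes with $\sigma$, so this is also the trace of the permutation that $\sigma$ induces on the simple modules.
\end{proof}

For $\chi=0$, the next consequence is a form of the highest weight theory for graded algebras of Holmes and Nakano \cite{HN}.

\begin{corollary}\label{torus}
If an algebraic torus $\mathbf S$ acts on $\g$ by restricted automorphisms fixing $\chi$, then $s(\g,\chi)=s(\g^{\mathbf S},\chi|_{\g^{\mathbf S}})$.
\end{corollary}

\begin{proof}
Elements of finite order prime to $p$ are dense in $\mathbf S$, so one of them has fixed subalgebra $\g^{\mathbf S}$. It stabilizes every simple module, because $\mathbf S$ is connected.
\end{proof}

\subsection{Reductive Lie algebras}
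The calculation below is the one that Springer used for Fourier transforms of semisimple orbits \cite{Sp}.

\begin{proof}[Proof of Theorem \ref{E}]
Let $\mathfrak t$ be the Lie algebra of a maximal torus of $\bG$. Every toral element is semisimple, and so it has a closed orbit which meets the finite set $X(\mathfrak t)$. Thus the components of $X(\g)$ are its $\bG$-orbits. The hypothesis on $p$ ensures that $C_{\bG}(x)$ is connected and is a Levi subgroup \cite{St}.

The orbit $O_x=\bG/C_{\bG}(x)$ fibres over $\bG/P_x$, and the fibre at $gP_x$ is the affine space $\Ad(g)(x+\mathfrak n_x)$. If $gP_x\notin\PP_{x,\chi}$, then $\chi$ is a nonconstant affine function on this fibre, so $\LL_\chi$ has no compactly supported cohomology there. We may therefore replace $O_x$ by the preimage of $\PP_{x,\chi}$. On this preimage, $\chi$ is pulled back from a function on the projective variety $\PP_{x,\chi}$. It is thus locally constant, and $\LL_\chi$ is trivial. Hence
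\[
H_c^i(O_x,\LL_\chi)\cong H^{i-2\dim\mathfrak n_x}(\PP_{x,\chi}).
\]
Summing over the orbits and applying Theorem \ref{A} completes the proof.
\end{proof}

\begin{corollary}\label{classical}
If $p$ is odd and $\g$ is $\mathfrak{gl}_m$, $\mathfrak{sp}_{2m}$ or $\mathfrak{so}_m$, then $s(\g,\chi)\leq p^{\mtrank(\g)}$ for every $\chi\in\g^*$.
\end{corollary}

\begin{proof}
Use the trace form to regard $\chi$ as an element of $\g$, with nilpotent part $e$. By Corollary \ref{torus} we may replace the classical group by the Levi subgroup centralizing the semisimple part of $\chi$. This is a product of classical groups; let $W$ be its Weyl group and $W_x$ the stabilizer of $x\in X(\mathfrak t)$. Now $\PP_{x,\chi}$ is the partial Springer fibre of $e$. Its cohomology is $H^*(\mathcal B_e)^{W_x}$, where $\mathcal B_e$ is the full Springer fibre \cite{BM}.

In good characteristic the $W$-module $H^*(\mathcal B_e)$ is the same as for the corresponding complex nilpotent element \cite{Sh}. Write it as $\bigoplus_\rho\rho\otimes M_\rho$, where $\rho$ runs over the irreducible representations of the component group of the centralizer of $e$. This group is abelian here, so $\dim\rho=1$. Up to a twist by the sign character, the nonzero $M_\rho$ are the restrictions to $W$ of pairwise non-isomorphic simple tempered modules of the graded Hecke algebra, all with the same central character \cite{Lu}. All simple modules with a given central character are composition factors of a single principal series module, whose restriction to $W$ is the regular representation \cite{KR}.

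Hence $H^*(\mathcal B_e)$ embeds in the regular representation, and $\dim H^*(\PP_{x,\chi})\leq|W:W_x|$. By Theorem \ref{E},
\[
s(\g,\chi)\leq\sum_{x\in X(\mathfrak t)/W}|W:W_x|=p^{\dim\mathfrak t}\leq p^{\mtrank(\g)}.\qedhere
\]
\end{proof}

\subsection{Hochschild cohomology and the fundamental group}
Let $A$ be a finite dimensional $k$-algebra. A presentation $\nu\colon kQ\to A$ with kernel $I$, not necessarily admissible, determines a linear map
\[
\theta_\nu\colon\Hom(\pi_1(Q,I),k^+)\longrightarrow\HH^1(A)
\]
whose image is a torus. Every maximal torus arises in this way \cite[Theorem 4.1]{BR1}.

\begin{corollary}
The union, over all presentations $\nu$, of the sets $\theta_\nu(\Hom(\pi_1(Q,I),\F_p))$ is a smooth closed subvariety of $\HH^1(A)$ and a derived invariant of $A$. It has no odd cohomology, and its cohomology ring is $G_0(\uu(\HH^1(A)))$. Its Euler characteristic with coefficients in $\LL_\chi$ is $s(\HH^1(A),\chi)$.
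\end{corollary}

\begin{proof}
The derivation representing $\theta_\nu(f)$ is diagonal, and its eigenvalues are values of $f$. So it is toral when $f$ takes values in $\F_p$. These classes form an $\F_p$-subspace which spans the torus $\operatorname{im}\theta_\nu$, and hence they are all of its toral elements. Every toral element lies in a maximal torus, so the union is $X(\HH^1(A))$. The restricted Lie algebra $\HH^1(A)$ is a derived invariant \cite{BR2}. The remaining statements follow from Lemma \ref{smooth} and Theorem \ref{A}.
\end{proof}

\begin{example}
Let $A=k[y]/(y^p)$, so that $\g=\HH^1(A)$ is the Witt algebra. Taking eigenvectors shows that the nonzero toral derivations are of two kinds.
\begin{itemize}
\item Those preserving the radical can be written uniquely as $jf\partial_f$, with $j\in\F_p^\times$ and $f\equiv y$ modulo $y^2$.
\item The others can be written uniquely as $f\partial_f$, with $f(0)=1$ and $f'(0)\neq0$. They come from non-admissible presentations.
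\end{itemize}
Hence
\[
|X(\g)(\F_q)|=1+(p-1)q^{p-2}+(q-1)q^{p-2},
\]
and Corollary \ref{points} gives $s(\g,0)=p$.

Now let $\chi(\delta)$ be the constant term of $\delta(y)$. It vanishes on the first kind and equals $1/f'(0)$ on the second. The exponential sum is therefore $1+(p-1)q^{p-2}-q^{p-2}$, and $s(\g,\chi)=p-1$. Both values agree with Chang's classification \cite{Ch}.
\end{example}

\end{document}
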